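\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\Var}{\mathbf{Var}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bg}{\bm{g}}
\newcommand{\bX}{\bm{X}}
\newcommand{\bY}{\bm{Y}}
\newcommand{\bxi}{\bm{\xi}}

\title{Tracy--Widom Fluctuations Are the Smallest Possible}
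\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How tightly can the norm, or the largest eigenvalue, of a $k\times k$ random matrix concentrate? For the classical Gaussian ensembles its relative fluctuations have order $k^{-2/3}$. For a Gaussian matrix with an arbitrary covariance structure, existing methods guarantee only order $k^{-1}$.

We show that $k^{-2/3}$ is the right answer:
\begin{itemize}
\item Every centered Gaussian $k\times k$ matrix $\bX$ satisfies $\Var\|\bX\|\ge c\,k^{-4/3}(\E\|\bX\|)^2$, which is optimal up to the absolute constant $c$. This follows from an anti-concentration inequality at the same scale, which also covers the largest eigenvalue and allows an arbitrary mean.
\item For linear images of smooth sub-Gaussian vectors, with arbitrary dependence, the same bound holds up to a logarithmic factor. So does a lower bound of Tracy--Widom type on the upper tail.
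\end{itemize}
The proofs are algorithmic. The edge of the spectrum can be located with so few adaptive linear measurements that a rescaling of the matrix by $1+o(k^{-2/3})$ goes unnoticed.
\end{abstract}

\section{Introduction}

The largest eigenvalue of a random matrix is a standard example of a random variable that is more concentrated than general principles predict \cite{Cha14}. For a $k\times k$ matrix from the Gaussian orthogonal ensemble (GOE), it is close to $2\sqrt{k}$, and Gaussian concentration bounds its fluctuations by $O(1)$. Tracy and Widom \cite{TW96} found the limit law, which lives at the much smaller scale $k^{-1/6}$. The \emph{relative} fluctuations thus have order $k^{-2/3}$.

Many random matrices in applications have none of the symmetry of the GOE. A general centered Gaussian matrix has the form
\[
\bX=\sum_{i=1}^n \bx_iA_i,\qquad \bx\sim N(0,I_n),
\]
where $A_1,\dots,A_n$ are arbitrary fixed matrices. Much is now known about the size of $\|\bX\|$ in this generality \cite{BBvH23}, and far less about its fluctuations. Even for independent entries, Brailovskaya and van Handel \cite{BvH24} observe that known methods cannot determine when, and by how much, a nonhomogeneous random matrix is superconcentrated.

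\medskip\noindent\textbf{This Work: The Extremal Problem.}
We settle the worst-case form of this problem, with fluctuations measured relative to the norm: \emph{among all Gaussian matrices of a given size, how small can the fluctuations of the norm be?} In particular, can carefully designed correlations make the edge of the spectrum more rigid than that of the GOE?

\medskip\noindent\textbf{Prior Work: Lower Bounds by Rescaling.}
A general Gaussian matrix obeys no single limit law, so a lower bound has to be proved directly. Chatterjee \cite{Cha19} put forward the problem of proving such bounds, and gave a method for it: perturb the input so slightly that its law hardly changes, and show that the output moves. For homogeneous functions such as norms, his perturbation is a rescaling. It gives the expected order for several problems in geometric optimization. For extreme eigenvalues it loses a factor of $k^{1/3}$, even on the GOE.

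\subsection{Our Results}

Two known bounds frame the problem. Their short derivations are in Appendix~\ref{app:baseline}.

\begin{observation}\label{obs:lower}
Every centered Gaussian $k\times k$ matrix satisfies $\Var\|\bX\|\ge c\,k^{-2}(\E\|\bX\|)^2$.
\end{observation}

\begin{observation}\label{obs:upper}
The GOE satisfies $\Var\|\bX\|\le C\,k^{-4/3}(\E\|\bX\|)^2$.
\end{observation}

To our knowledge, Observation~\ref{obs:lower} was the best bound valid for all covariance structures. It holds for every matrix norm and is tight for the Frobenius norm, so an improvement must use something specific to the operator norm.

\medskip\noindent\textbf{A Sharp Bound for Gaussian Matrices.}
Our main result is that the GOE is extremal up to a constant factor.

\begin{theorem}[Informal version of Theorem~\ref{thm:gaussian}]\label{thm:intro-gaussian}
The norm of a centered Gaussian $k\times k$ matrix falls in any given window of relative width $o(k^{-2/3})$ with probability $o(1)$. Consequently
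\[
\inf_{\bX}\ \frac{\Var\|\bX\|}{(\E\|\bX\|)^2}=\Theta(k^{-4/3}),
\]
where the infimum is over all nonzero centered Gaussian $k\times k$ matrices.
\end{theorem}

There is no assumption on the covariance, and no logarithmic factor is lost. The formal statement also treats the largest eigenvalue and matrices with nonzero mean.

\medskip\noindent\textbf{Beyond Gaussian Matrices.}
At the price of a logarithm, the Gaussian coefficients can be replaced by any sub-Gaussian vector with a smooth density (Definition~\ref{def:regular}). Its coordinates need not be independent.

\begin{theorem}[Informal version of Theorem~\ref{thm:regular}]\label{thm:intro-regular}
Let $\bX=\sum_i\bxi_iA_i$ with $\bxi$ smooth and sub-Gaussian. The relative fluctuations of $\|\bX\|$ have order at least $(k\log k)^{-2/3}$. Moreover, $\|\bX\|$ exceeds its median by a factor of $1+\eps$ with probability at least $c\exp(-Ck\eps^{3/2}\log(k/\eps))$.
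\end{theorem}

The exponent $k\eps^{3/2}$ is that of the GOE \cite{LR10}. Some smoothness is necessary: the norm of a diagonal matrix with independent entries uniform on $[-1,1]$ has relative fluctuations of order $1/k$.

\subsection{Techniques}

We sketch the two proofs informally, beginning with the simpler one.

\subsubsection{Overview of Theorem~\ref{thm:intro-regular}}

An observer who makes $N$ linear measurements of a Gaussian vector, even adaptively, cannot detect a rescaling by $1+\eps$ unless $\eps^2N\gtrsim1$. We show that the same is true for smooth sub-Gaussian vectors. Reading the whole matrix takes $N=k^2$ measurements, and this gives Observation~\ref{obs:lower}.

But the norm can be found without reading the whole matrix. The Lanczos method finds it to relative accuracy $\eps$ with about $\eps^{-1/2}\log k$ matrix-vector products \cite{KW92}, each of which is $k$ linear measurements. If the norm were confined to a window of relative width $\eps$, this method would detect a rescaling by $1+3\eps$. Hence $\eps^{2}\cdot k\eps^{-1/2}\log k\gtrsim1$, that is, $\eps\gtrsim(k\log k)^{-2/3}$.

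\subsubsection{Overview of Theorem~\ref{thm:intro-gaussian}}

The logarithm is the cost of filtering out a large cluster of eigenvalues just inside the edge. A general Gaussian matrix can have such clusters, and we remove them by preconditioning.

The key point is that a large cluster is easy to measure. Let $P$ be a polynomial that is close to $1$ on a cluster of $m$ eigenvalues and small elsewhere. For a Gaussian vector $\bg$, the statistic $\bg^\top P(\bX)\bg$ estimates $\tr P(\bX)\approx m$ with error only about $\sqrt m$. Compute it once, and then imagine computing it again with a fresh vector. The two estimates nearly agree. They must still agree if we slightly rescale the part of $\bX$ that the first computation left unseen, because the second computation cannot detect this rescaling. So the cluster hardly depends on the unseen part (Lemma~\ref{lem:stable}).

The observed part therefore predicts the cluster well, and using it as a preconditioner moves most of the cluster away from the edge. We repeat this at finer and finer resolutions, each time reducing a bound of $m$ on the cluster size to $m^{3/4}$. The costs of the rounds grow at least geometrically, so the last round dominates the total. At its resolution, which has order $k^{-2/3}$, only boundedly many eigenvalues remain near the edge and no logarithm is needed.

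\subsection{Related Work}

Tracy--Widom limits are known for Wigner matrices \cite{Sos99}, for correlated matrices under mean-field and decay assumptions \cite{AC17,AEKS20}, and for wide band matrices and other variance profiles that mix quickly enough \cite{Sod10,LZ25}. Where they apply, these results say much more than ours. The superconcentration inequalities of \cite{BvH24} bound the upper tail of the norm from above for independent entries, and so go in the opposite direction.

Anti-concentration and variance bounds for suprema of general Gaussian processes appear in \cite{CCK15,DEZ15,Gie23}; such bounds are used to analyze the bootstrap in operator norm \cite{LEM23}. They guarantee fluctuations of order $\sigma^2/(\sigma+\E\sup)$, where $\sigma^2$ is the smallest variance in the process. For the GOE this is again a relative scale of $1/k$.

Several ideas in our proofs have precedents. The rescaling is from \cite{Cha19}. Algorithms that read little of their input have been used to prove probabilistic inequalities in \cite{OS07,SS10}, and through relative entropy in \cite{DM23}. Conditioning a Gaussian matrix on adaptive matrix-vector products is standard in query lower bounds \cite{SER18,BHSW20}; those works deduce limits on algorithms from random matrix theory, while we argue the other way. For the GOE, it is known that the top eigenvalue is governed by about $k^{1/3}$ rows of the tridiagonal form \cite{ES07}. The trace estimator is due to Girard \cite{Gir89} and Hutchinson \cite{Hut89}.

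Two refinements remain open. We do not know whether the logarithm in Theorem~\ref{thm:intro-regular} can be removed, or whether the exponent $1/6$ in Theorem~\ref{thm:gaussian}, which does not affect the scale $k^{-2/3}$, can be raised to $1$. A broader question is: \emph{which features of the covariance determine the fluctuations of a given Gaussian matrix?}

\section{Preliminaries}

Random inputs are written in boldface. The letters $c,C$ denote positive absolute constants that may change from line to line. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $\preceq$ for the semidefinite order. A \emph{pencil} is an affine map from $\R^n$ to the real symmetric $k\times k$ matrices.

For an affine subspace $H\subseteq\R^n$, let $o(H)$ be its point nearest the origin, and let $\gamma_H$ be the standard Gaussian measure on $H$ centered at $o(H)$. We write $\gamma=\gamma_{\R^n}$. Statements about $\gamma$ apply to $\gamma_H$ on taking $o(H)$ as the origin.

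\subsection{Adaptive Linear Queries}

An \emph{$N$-query algorithm} accesses its input $x\in\R^n$ by asking for at most $N$ values $\langle a,x\rangle$. Each $a$ is a Borel function of the earlier answers and of a random seed independent of the input. Computation is free. For a pencil $L$ and a known vector $v$, the product $L(x)v$ costs $k$ queries.

By Gram--Schmidt we may assume that the query vectors are orthonormal. When convenient we add dummy queries, so that there are exactly $\min\{N,n\}$. The next fact follows by induction on the queries, since orthogonal components of a standard Gaussian vector are independent.

\begin{fact}\label{fact:condition}
Let the input be $\bx\sim\gamma$. Conditioned on the seed and the answers so far, $\bx$ has law $\gamma_H$, where $H$ is the affine subspace of points consistent with those answers.
\end{fact}

\begin{lemma}\label{lem:tv}
Let $\bx\sim\gamma$, $\alpha\ge0$ and $v\in\R^n$. The outputs of an $N$-query algorithm on $\bx$ and on $(1+\alpha)\bx+v$ have total variation distance at most $\alpha\sqrt N+|v|$.
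\end{lemma}

\begin{proof}
Fix the seed. Given the earlier answers, the answer to the $j$th query $a_j$ has law $N(0,1)$ in the first case and $N(\langle a_j,v\rangle,(1+\alpha)^2)$ in the second. The relative entropy of the first law with respect to the second is
\[
\ln(1+\alpha)+\frac{1+\langle a_j,v\rangle^2}{2(1+\alpha)^2}-\frac12\le\alpha^2+\frac{\langle a_j,v\rangle^2}{2}.
\]
By the chain rule and orthonormality, the relative entropy between the two answer sequences is at most $N\alpha^2+|v|^2/2$. Now apply Pinsker's inequality.
\end{proof}

\subsection{Chebyshev Filters}

\begin{lemma}\label{lem:cheb}
Let $0<\Delta\le R$ and $0<\eta\le1/2$. There is a polynomial $\chi$ of degree at most $C\sqrt{R/\Delta}\,\ln(1/\eta)$ with $\chi(-\Delta)=1$ and $|\chi|\le\eta$ on $[0,R]$. Moreover,
\[
r(\ell):=\frac{1-\chi(\ell)}{1+\ell/\Delta}
\]
is a polynomial, and $\chi(\ell)\ge1$ and $r(\ell)\ge1/2$ for all $\ell\le-\Delta$.
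\end{lemma}

\begin{proof}
Take $\chi(\ell)=T_d(1-2\ell/R)/T_d(1+2\Delta/R)$, where $T_d$ is the Chebyshev polynomial. For $0\le a\le1$ we have $T_d(1+2a)\ge\frac12(1+2\sqrt a)^d\ge\frac12e^{d\sqrt a}$, so $d=\lceil\sqrt{R/\Delta}\,\ln(2/\eta)\rceil$ suffices. On $(-\infty,0]$ the function $\chi$ is decreasing and convex. The number $-r(\ell)/\Delta$ is the slope of its chord between $\ell$ and $-\Delta$. Hence $r(\ell)\ge r(0)\ge1-\eta$ for $\ell\le-\Delta$.
\end{proof}

\section{An $\Omega(k^{-2/3})$ Lower Bound for Gaussian Matrices}

A \emph{Gaussian matrix} is a real random matrix whose entries are jointly Gaussian, with any mean and covariance. This section proves the following.

\begin{theorem}\label{thm:gaussian}
Let $\bX$ be a symmetric Gaussian $k\times k$ matrix, and let $\bY=\lmax(\bX)-\lmax(\E\bX)$. For all $t>0$ and $\eps>0$,
\[
\Pr\big[t\le\bY\le(1+\eps)t\big]\le C\big(\eps k^{2/3}\big)^{1/6}.
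\]
In particular, $\Var[\bY]\ge c\,k^{-4/3}(\E\bY)^2$. The same conclusions hold for $\bY=\|\bX\|-\|\E\bX\|$ when $\bX$ is any Gaussian matrix with at most $k$ rows and $k$ columns.
\end{theorem}

Complex matrices are covered by viewing them as real matrices of twice the size. The main step is an algorithm that certifies approximate positivity of a Gaussian pencil with no logarithmic overhead. Throughout, $u_*$ is a sufficiently large absolute constant.

\begin{proposition}\label{prop:certify}
Let $L$ be a pencil, let $0<\delta\le k^{-2/3}$, and let $u\ge u_*$ satisfy $\delta u^{12}\le1$. Put
\[
K=\{x\in\R^n:\delta I\preceq L(x)\preceq I\}.
\]
The algorithm \textsc{Certify} of Figure~\ref{fig:certify} makes at most $k/\sqrt\delta$ queries, and:
\begin{enumerate}
\item If $\lmin(L(x))\le-\delta u^{12}$, then it accepts $x$ with probability at most $C/u$.
\item For $\bx\sim\gamma$, the probability that $\bx\in K$ and it rejects $\bx$ is at most $C/u$.
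\end{enumerate}
\end{proposition}

The algorithm has $J$ rounds, with parameters $u_1>\dots>u_J=u$ related by $u_{j+1}=u_j^{3/4}$. Here $J\ge1$ is the least integer for which $u_1^{120}\ge k$. Round $j$ works at resolution
\[
\Delta_j:=\delta u_j^{12}.
\]
All resolutions are at most $1$: for $J=1$ this is a hypothesis, and for $J>1$ we have $u_1^{12}=u_2^{16}<k^{2/15}$. Let $\chi_j,r_j$ be given by Lemma~\ref{lem:cheb} with $\Delta=\Delta_j$, $R=2u_j^2$ and $\eta=u_j^{-120}$, and set
\[
\varphi_j(\ell):=(1+\ell/\Delta_j)^{-32},\qquad P_j:=r_j^{32},\qquad q_j:=34\deg\chi_j.
\]
The trace of $\varphi_j$ is a smoothed count of the eigenvalues below $\Delta_j$. Since $P_j=(1-\chi_j)^{32}\varphi_j$, we have
\begin{equation}\label{eq:approx}
|P_j-\varphi_j|\le Cu_j^{-120}\varphi_j\ \text{ on }[0,2u_j^2],
\qquad
q_j\le\frac{C\ln u_j}{u_j^5\sqrt\delta}\le\frac1{u_j\sqrt\delta}.
\end{equation}
We have not optimized these exponents.

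\begin{figure}[t]
\centering
\fbox{\parbox{0.93\textwidth}{
\textbf{Input:} Query access to $x\in\R^n$; the pencil $L$; parameters $\delta,u$.\\[0.3em]
\textbf{Output:} ``Accept'' or ``reject.''\\[0.6em]
\textsc{Certify}$(x)$:
\begin{enumerate}
\item Set $K_0:=K$. For $j=1,\dots,J$:
\begin{enumerate}
\item Let $H_j$ be the affine subspace of points consistent with all answers so far. If $\gamma_{H_j}(K_{j-1})<1/u_j$, halt and reject.
\item Let $b_j$ be the mean of $\gamma_{H_j}$ conditioned on $K_{j-1}$. Define
\[
M_j(y):=L(b_j)^{-1/2}L(y)L(b_j)^{-1/2},\qquad K_j:=\{y\in K_{j-1}:M_j(y)\preceq u_j^2I\}.
\]
\item Draw $\bg_j\sim N(0,I_k)$ and compute $M_j(x)^i\bg_j$ for $i=1,\dots,q_j$.
\end{enumerate}
\item Accept if $\bg_J^\top(P_J\chi_J^2)\big(M_J(x)\big)\,\bg_J\le u^{-2}$, and reject otherwise.
\end{enumerate}
}}
\caption{The certification algorithm. Only Step 1(c) makes queries. The sets $K_j$ are closed and convex, so $b_j\in K_{j-1}\subseteq K$ and $\delta I\preceq L(b_j)\preceq I$.}
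\label{fig:certify}
\end{figure}

\subsection{Useful Preliminaries}

A polynomial filter is useful only on a bounded interval. The first lemma shows that preconditioning at the mean keeps the spectrum bounded.

\begin{lemma}\label{lem:center}
Let $u\ge u_*$, let $K$ be a closed convex set with $\gamma(K)\ge1/u$, and let $b$ be the mean of $\gamma$ conditioned on $K$. Then $b$ is an interior point of $K$ and $|b|\le\sqrt{2\ln u}$. If $L$ is a pencil with $L\succeq0$ on $K$, then
\[
\Pr_{\bx\sim\gamma}\big[L(\bx)\preceq u^2L(b)\big]\ge1-1/u.
\]
\end{lemma}

\begin{proof}
Put $s=\sqrt{2\ln u}$. By Jensen's inequality, $e^{|b|^2}\le\E[e^{\langle b,\bx\rangle}\mid\bx\in K]\le ue^{|b|^2/2}$, so $|b|\le s$.

Consider a halfspace $\{\langle a,\cdot\rangle\le h\}$ containing $K$, with $|a|=1$. Conditioned on $K$, the variable $h-\langle a,\bx\rangle$ is nonnegative and has density at most $u/2$. Its mean $h-\langle a,b\rangle$ is therefore at least $1/u$. So $K$ contains the ball of radius $1/u$ about $b$, and the gauge
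\[
\psi(y):=\inf\{t>0:b+y/t\in K\}
\]
is $u$-Lipschitz.

For $x\in K$ we have $\psi(x)\le\psi(x-b)+u|b|\le1+us$. By Gaussian concentration \cite{BLM13}, $\psi(\bx)$ deviates from its mean by at least $uz$ in a given direction with probability at most $e^{-z^2/2}$. Since $\gamma(K)\ge e^{-s^2/2}$, it follows that $\E\psi(\bx)\le1+2us$. Applying concentration to $-\bx$, we get with probability at least $1-1/u$ that
\[
\psi(b-\bx)\le\psi(-\bx)+us\le1+4us\le u^2-1.
\]
In that case $b+(b-\bx)/(u^2-1)\in K$. The value of $L$ at this point is $(u^2L(b)-L(\bx))/(u^2-1)$, which is therefore positive semidefinite.
\end{proof}

The second lemma says that once a trace has been estimated, it is insensitive to a dilation of the randomness that remains.

\begin{lemma}\label{lem:stable}
Let $M$ be a pencil, let $P$ be a polynomial of degree at most $q$, and write $S(y)=P(M(y))$. Let $\bx\sim\gamma_H$ and $\bg\sim N(0,I_k)$ be independent. Compute $M(\bx)^i\bg$ for $i=1,\dots,q$, and let $H'\subseteq H$ be the affine subspace consistent with the answers. Let $b\in H'$ be determined by $\bg$ and the answers, with $|b-o(H')|\le\rho$. For $\alpha\ge0$ put
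\[
\bx^+:=\bx+\alpha(\bx-b).
\]
Then for $u\ge2$, except with probability $16/u+\alpha(\sqrt{kq}+\rho)$,
\[
\big|\tr S(\bx^+)-\tr S(\bx)\big|\le3u^3\big(\|S(\bx)\|_F+\|S(\bx^+)\|_F\big).
\]
\end{lemma}

\begin{proof}
Call a vector $g$ \emph{typical} for a symmetric matrix $S$ if
\[
|g^\top Sg-\tr S|\le u\|S\|_F\qquad\text{and}\qquad\|S\|_F/u\le|Sg|\le u\|S\|_F.
\]
For fixed $S$, a standard Gaussian vector is typical except with probability $4/u$. To check this, assume $\|S\|_F=1$. The first inequality fails with probability at most $2/u^2$ by Chebyshev's inequality, and the last with probability at most $1/u^2$ by Markov's. If $s_i$ are the eigenvalues of $S$, then
\[
\E e^{-u^2|S\bg|^2/2}=\prod_i(1+u^2s_i^2)^{-1/2}\le1/u,
\]
so the middle inequality fails with probability at most $\sqrt e/u$.

Let $\tau=\bg^\top S(\bx)\bg$, which is determined by $\bg$ and the answers. Consider the following $kq$-query test on an input $y\in H'$. It draws a fresh $\bg'\sim N(0,I_k)$, computes $S(y)\bg'$, and \emph{passes} if
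\[
|\bg'^\top S(y)\bg'-\tau|\le2u^2\,|S(y)\bg'|.
\]
The test passes on $\bx$ whenever $\bg$ and $\bg'$ are both typical for $S(\bx)$. Each of them is independent of $\bx$, so the test fails on $\bx$ with probability at most $8/u$.

Now condition on $\bg$ and the answers. Then $\tau$, $b$ and $H'$ are fixed, and $\bx\sim\gamma_{H'}$ by Fact~\ref{fact:condition}. Apply Lemma~\ref{lem:tv} within $H'$ and average over the conditioning. This shows that the test fails on $\bx^+$ with probability at most $8/u+\alpha(\sqrt{kq}+\rho)$.

Finally, $\bg'$ is independent of $\bx^+$. So, except with the stated probability, the test passes on $\bx^+$, the vector $\bg'$ is typical for $S(\bx^+)$, and $\bg$ is typical for $S(\bx)$. The triangle inequality then gives
\[
|\tr S(\bx^+)-\tr S(\bx)|\le u\|S(\bx^+)\|_F+2u^3\|S(\bx^+)\|_F+u\|S(\bx)\|_F.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:certify}}

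Since $u_j\ge2u_{j+1}$, we have $\sum_j1/u_j\le2/u$. By \eqref{eq:approx}, the number of queries is at most $k\sum_jq_j\le k/\sqrt\delta$. The polynomial $P_J\chi_J^2$ has degree at most $q_J$, so Step 2 needs no further queries.

\paragraph{Item 1.}
Suppose that $\lmin(L(x))\le-\Delta_J$ and that the algorithm reaches Step 2. As $L(b_J)\preceq I$, the matrix $L(x)+\Delta_JL(b_J)$ is not positive definite. So $M_J(x)$ has an eigenvalue at most $-\Delta_J$, with a unit eigenvector $v$ that is fixed before $\bg_J$ is drawn. The polynomial $P_J\chi_J^2$ is nonnegative on $\R$, and by Lemma~\ref{lem:cheb} it is at least $2^{-32}$ at this eigenvalue. Acceptance thus requires $|\langle\bg_J,v\rangle|\le2^{16}/u$, which has probability at most $C/u$.

\paragraph{Item 2.}
Let $E_j$ be the event that the algorithm reaches Step 1(b) of round $j$, that $\bx\in K_j$, and that
\[
\Phi_j:=\tr\varphi_j(M_j(\bx))\le u_j^{120}.
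\]
At the start of round $j$ the set $K_{j-1}$ is known, and $\bx$ has conditional law $\gamma_{H_j}$. So the probability that $\bx\in K_{j-1}$ and round $j$ rejects is at most $1/u_j$. By Lemma~\ref{lem:center}, the probability that round $j$ reaches Step 1(b) and $\bx\in K_{j-1}\setminus K_j$ is also at most $1/u_j$. We call these two events the \emph{failures of round $j$}. Since $\Phi_1\le k\le u_1^{120}$ whenever $\bx\in K_1$, we get
\[
\Pr[\bx\in K\text{ and not }E_1]\le2/u_1.
\]

\begin{claim}\label{claim:step}
For $1\le j<J$ we have $\Pr[E_j\setminus E_{j+1}]\le C/u_{j+1}$.
\end{claim}

Given the claim, $\Pr[\bx\in K\text{ and not }E_J]\le C/u$. The event $E_J$ does not depend on $\bg_J$. On it the spectrum of $M_J(\bx)$ lies in $[0,u^2]$, so the mean over $\bg_J$ of the statistic in Step 2 is at most $Cu^{-240}\Phi_J\le Cu^{-120}$. By Markov's inequality, Step 2 then rejects with probability at most $C/u$. This proves Item 2.

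\begin{proof}[Proof of Claim~\ref{claim:step}]
Write $w=u_j$, $\Delta=\Delta_j=\delta w^{12}$ and $\varphi=\varphi_j$. Then $\Delta_{j+1}=\delta w^9$, and our goal is to show $\Phi_{j+1}\le w^{90}$.

Condition on the rounds before $j$, and apply Lemma~\ref{lem:stable} to Step 1(c) of round $j$. Use the pencil $M_j$, the polynomial $P_j$, the parameter $w$ in place of $u$, and
\[
\alpha=\delta/w^2,\qquad b=b_{j+1},\qquad\rho=\sqrt{2\ln w}.
\]
(If round $j+1$ rejects, take $b=o(H_{j+1})$.) This value of $\rho$ is valid by Lemma~\ref{lem:center}. Since $\delta\le k^{-2/3}$,
\[
\alpha\big(\sqrt{kq_j}+\rho\big)\le w^{-2}\big(\delta^{3/4}\sqrt k+\rho\big)\le1/w.
\]
So, except with probability $17/w+2/u_{j+1}$, the conclusion of Lemma~\ref{lem:stable} holds and neither failure of round $j+1$ occurs. Assume this, and assume $E_j$. Then round $j+1$ reaches Step 1(b) and $\bx\in K_{j+1}$. The rest of the argument is deterministic.

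Put $M=M_j(\bx)$, $D=M_j(b_{j+1})$ and $M^+=M_j(\bx^+)=M-\alpha(D-M)$. Both $\bx$ and $b_{j+1}$ lie in $K_j$, and $L(b_j)\preceq I$. Therefore
\[
\delta I\preceq M,D\preceq w^2I\qquad\text{and}\qquad0\preceq M-\delta I\preceq M^+\preceq2w^2I.
\]

\smallskip\noindent\emph{Step 1: The smoothed count barely moves.}
Let $\Phi^+=\tr\varphi(M^+)$. As $\delta\le\Delta/2$, we have $\varphi(\ell-\delta)\le2^{32}\varphi(\ell)$ for $\ell\ge0$, and so $\Phi^+\le C\Phi_j\le Cw^{120}$. By \eqref{eq:approx}, the traces of $P_j(M)$ and $P_j(M^+)$ are within $C$ of $\Phi_j$ and $\Phi^+$ respectively. Since $\varphi^2\le\varphi$ on $[0,\infty)$, both matrices have Frobenius norm at most $Cw^{60}$. Lemma~\ref{lem:stable} now gives
\begin{equation}\label{eq:barely}
\Phi^+-\Phi_j\le Cw^{63}.
\end{equation}

\smallskip\noindent\emph{Step 2: The new preconditioner is small near the edge.}
Let $G=(I+M/\Delta)^{-1}$. Since $\varphi$ is convex, so is $A\mapsto\tr\varphi(A)$ on positive semidefinite matrices. Hence
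\[
\Phi^+-\Phi_j\ge\tr\big(\varphi'(M)(M^+-M)\big)=\frac{32\alpha}{\Delta}\,\tr\big(G^{33}(D-M)\big).
\]
Here $\Delta/\alpha=w^{14}$. Also $\Phi_j\le\min\{k,w^{120}\}\le\sqrt k\,w^{60}$ and $\delta\sqrt k\le1$, so
\[
\tr(G^{33}M)\le\Delta\Phi_j\le w^{72}.
\]
Together with \eqref{eq:barely}, this yields $\tr(G^{33}D)\le Cw^{77}$. Let $\Pi$ be the spectral projection of $M$ onto the eigenvalues at most $\Delta$. Then $\Pi\preceq2^{33}G^{33}$, and as $D\succeq0$,
\begin{equation}\label{eq:small}
\tr(\Pi D)\le Cw^{77}.
\end{equation}

\smallskip\noindent\emph{Step 3: The new count.}
The matrices $M_{j+1}(\bx)^{-1}$ and $D^{1/2}M^{-1}D^{1/2}$ are both similar to $L(\bx)^{-1}L(b_{j+1})$. So $\Delta_{j+1}M_{j+1}(\bx)^{-1}$ has the same eigenvalues as $S_1+S_2$, where
\[
S_1:=\Delta_{j+1}D^{1/2}M^{-1}\Pi D^{1/2},\qquad S_2:=\Delta_{j+1}D^{1/2}M^{-1}(I-\Pi)D^{1/2}
\]
are positive semidefinite. Write $s_i(\cdot)$ for the $i$th largest eigenvalue, and let $f(s)=\min\{1,s\}^{32}$. We have $\varphi_{j+1}(\ell)\le f(\Delta_{j+1}/\ell)$ for $\ell>0$, and $f(a+a')\le2a+(2a')^{32}$ for $a,a'\ge0$. Weyl's inequality gives
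\[
s_{2i}(S_1+S_2)\le s_{2i-1}(S_1+S_2)\le s_i(S_1)+s_i(S_2).
\]
It follows that
\[
\Phi_{j+1}\le\sum_if\big(s_i(S_1+S_2)\big)\le4\tr S_1+2^{33}\tr S_2^{32}.
\]

For the first term, $M^{-1}\Pi\preceq\Pi/\delta$ and \eqref{eq:small} give $\tr S_1\le w^9\tr(\Pi D)\le Cw^{86}$. For the second, $\Delta_{j+1}\|D\|\le\Delta/w$, so $s_i(S_2)\le(\Delta/w)\,s_i(M^{-1}(I-\Pi))$. For $\ell>\Delta$ we have $(\Delta/\ell)^{32}\le2^{32}\varphi(\ell)$. Hence
\[
\tr S_2^{32}\le(2/w)^{32}\Phi_j\le Cw^{88}.
\]
Altogether $\Phi_{j+1}\le Cw^{88}\le w^{90}$, because $w\ge u_*$. Thus $E_{j+1}$ holds.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gaussian}}

\paragraph{Case 1: The largest eigenvalue, with $\E\bX=0$.}
Write $\bX=Z(\bx)$, where $\bx\sim\gamma$ and $Z$ is a linear pencil. After rescaling we may assume $(1+\eps)t=1$. Define $u$ and $\delta$ by
\[
\eps=k^{-2/3}u^{-6},\qquad\delta=k^{-2/3}u^{-20}.
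\]
We must show that $\Pr[t\le\lmax(\bX)\le1]\le C/u$. Let $K'=\{x:Z(x)\preceq I\}$. We may assume $u\ge u_*$ and $\gamma(K')\ge1/u$, since otherwise there is nothing to prove.

Let $b$ be the mean of $\gamma$ conditioned on $K'$. By Lemma~\ref{lem:center} it is an interior point, so $(1+s)b\in K'$ for some $s>0$. Hence $B:=I-Z(b)$ is positive definite. Define
\[
L_0(x):=B^{-1/2}(I-Z(x))B^{-1/2},\qquad L(x):=\frac{L_0(x)}{2u^2}+\delta I,
\]
and run \textsc{Certify} with $L,\delta,u$. Since $L_0(b)=I$, Lemma~\ref{lem:center} gives $L_0(\bx)\preceq u^2I$ except with probability $1/u$. If this holds and $\bx\in K'$, then $\delta I\preceq L(\bx)\preceq I$. By Item 2 of Proposition~\ref{prop:certify},
\begin{equation}\label{eq:complete}
\Pr[\textsc{Certify}\text{ accepts }\bx]\ge\Pr[\lmax(\bX)\le1]-C/u.
\end{equation}

Next consider the dilation $T(x):=b+(1+4\eps)\big((1+\eps)x-b\big)$. As $L_0$ is affine,
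\[
L_0(T(x))=(1+4\eps)L_0\big((1+\eps)x\big)-4\eps I.
\]
If $\lmax(Z(x))\ge t$, then $L_0((1+\eps)x)$ is not positive definite. Using $\eps=\delta u^{14}$, we then get
\[
\lmin\big(L(T(x))\big)\le-2\delta u^{12}+\delta\le-\delta u^{12}.
\]
By Item 1 of Proposition~\ref{prop:certify},
\begin{equation}\label{eq:sound}
\Pr[\textsc{Certify}\text{ accepts }T(\bx)]\le\Pr[\lmax(\bX)<t]+C/u.
\end{equation}

Finally, $T(x)=(1+\alpha)x-4\eps b$ with $0\le\alpha\le6\eps$, and the algorithm makes at most $k/\sqrt\delta=k^{4/3}u^{10}$ queries. By Lemma~\ref{lem:tv}, the left sides of \eqref{eq:complete} and \eqref{eq:sound} differ by at most
\[
6\eps k^{2/3}u^5+4\eps\sqrt{2\ln u}\le C/u.
\]
Subtracting \eqref{eq:sound} from \eqref{eq:complete} gives the required bound.

\paragraph{Case 2: The largest eigenvalue, with arbitrary mean.}
Let $A=\E\bX$ and $B=(\lmax(A)+t)I-A$, so that $B\succeq tI$. The matrix $\bX'=B^{-1/2}(\bX-A)B^{-1/2}$ is centered and Gaussian. If $\bY\ge t$, then $B-(\bX-A)$ is not positive definite, so $\lmax(\bX')\ge1$. If $\bY\le(1+\eps)t$, then $\bX-A\preceq B+\eps tI\preceq(1+\eps)B$, so $\lmax(\bX')\le1+\eps$. Now apply Case 1 to $\bX'$.

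\paragraph{Case 3: The norm.}
Apply Case 2 to $\left(\begin{smallmatrix}0&\bX\\\bX^\top&0\end{smallmatrix}\right)$. This matrix has size at most $2k$ and largest eigenvalue $\|\bX\|$, and its mean has largest eigenvalue $\|\E\bX\|$.

\paragraph{The variance.}
In each case $\mu:=\E\bY\ge0$ by Jensen's inequality, and we may assume $\mu>0$. Suppose that $\Var[\bY]\le s^2\mu^2$ with $0<s\le1/4$. By Chebyshev's inequality, $\bY\in[(1-2s)\mu,(1+2s)\mu]$ with probability at least $3/4$. The endpoints of this interval have ratio at most $1+8s$. So $3/4\le C(8sk^{2/3})^{1/6}$, that is, $s\ge ck^{-2/3}$. \qed

\medskip
Theorem~\ref{thm:intro-gaussian} follows from Theorem~\ref{thm:gaussian} and Observation~\ref{obs:upper}.

\section{An $\Omega((k\log k)^{-2/3})$ Lower Bound for Smooth Ensembles}

\begin{definition}\label{def:regular}
Let $\kappa\ge1$. A random vector $\bxi\in\R^n$ is \emph{$\kappa$-regular} if it has a density $e^{-V}$ with $V\in C^2(\R^n)$ and $\nabla^2V\preceq I$, and if $\E e^{\langle a,\bxi\rangle}\le e^{\kappa|a|^2/2}$ for all $a\in\R^n$.
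\end{definition}

The standard Gaussian is $1$-regular, and a vector of independent $\kappa$-regular coordinates is $\kappa$-regular. The sum of any sub-Gaussian vector with variance proxy $\sigma^2$ and an independent standard Gaussian is $(1+\sigma^2)$-regular. Log-concavity is not required. The normalization $\nabla^2V\preceq I$ is harmless, since a scale factor can be absorbed into the matrices below.

\begin{theorem}\label{thm:regular}
Let $\bX=\sum_i\bxi_iA_i$, where $\bxi$ is $\kappa$-regular and the $A_i$ are real matrices with at most $k$ rows and $k$ columns. Let $t>0$ and $0<\eps\le1/6$, and put
\[
\Gamma:=\kappa\ln(2\kappa)\cdot k\eps^{3/2}\ln(k/\eps).
\]
\begin{enumerate}
\item $\Pr[t\le\|\bX\|\le(1+\eps)t]\le C\sqrt\Gamma$.
\item If $\Pr[\|\bX\|\ge t]\ge1/2$, then $\Pr[\|\bX\|>(1+\eps)t]\ge\frac18e^{-C\Gamma}$.
\end{enumerate}
\end{theorem}

\subsection{Useful Preliminaries}

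We need a substitute for Lemma~\ref{lem:tv}. The difficulty is that adaptive queries to a non-Gaussian vector might steer toward directions in which the vector is large. Regularity limits how much they can gain.

\begin{lemma}\label{lem:kl}
Let $\bxi$ be $\kappa$-regular and let $0\le\alpha\le1/2$. The relative entropy of the output of an $N$-query algorithm on $\bxi$, with respect to its output on $\bxi/(1+\alpha)$, is at most $4\kappa\ln(2\kappa)N\alpha^2$.
\end{lemma}

\begin{proof}
By convexity and data processing, it suffices to fix the seed and compare the answer sequences. We may assume that there are exactly $N\le n$ orthonormal queries. For $y\in\R^N$, let the columns of $U_y$ be the queries asked when the answers are $y$. Complete $U_y$ measurably to an orthogonal matrix $(U_y\ U'_y)$.

The map $(y,z)\mapsto U_yy+U'_yz$ is a bijection of $\R^n$; its inverse is computed by running the algorithm. It preserves the Euclidean norm and, by Fact~\ref{fact:condition}, the measure $\gamma$. Hence it preserves Lebesgue measure. For $s>0$, the answers on input $\bxi/s$ therefore have density
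\[
p_s(y)=s^Nm_y(sy),\qquad\text{where }m_y(v):=\int e^{-V(U_yv+U'_yz)}\,dz.
\]
For fixed $y$, the function $m_y$ is the density of $U_y^\top\bxi$. Since $V(x+h)+V(x-h)-2V(x)\le|h|^2$, Cauchy--Schwarz gives
\begin{equation}\label{eq:midpoint}
m_y(v+h)\,m_y(v-h)\ge e^{-|h|^2}m_y(v)^2.
\end{equation}

We first bound the size of the answers. For any $a,v\in\R^N$, pairing $h$ with $-h$ and using \eqref{eq:midpoint} with the AM--GM inequality gives
\[
e^{\kappa|a|^2/2}\ge\int m_y(v+h)e^{\langle a,v+h\rangle}\,dh\ge(2\pi)^{N/2}e^{\langle a,v\rangle}m_y(v).
\]
Taking $v=y$ and $a=y/\kappa$, we get $p_1(y)\le(2\pi)^{-N/2}e^{-|y|^2/(2\kappa)}$. So for $\by\sim p_1$ we have $\E e^{|\by|^2/(4\kappa)}\le(2\kappa)^{N/2}$, and by Jensen's inequality $\E|\by|^2\le2\kappa\ln(2\kappa)N$.

Now apply \eqref{eq:midpoint} with $v=y$ and $h=\alpha y$:
\[
\KL(p_1\|p_{1+\alpha})+\KL(p_1\|p_{1-\alpha})
=\E\ln\frac{p_1(\by)^2}{p_{1+\alpha}(\by)\,p_{1-\alpha}(\by)}
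\le-N\ln(1-\alpha^2)+\alpha^2\E|\by|^2.
\]
Both terms on the left are nonnegative, and $-\ln(1-\alpha^2)\le\frac43\alpha^2\le2\kappa\ln(2\kappa)\alpha^2$.
\end{proof}

The next lemma is a form of the Lanczos bound of Kuczy\'nski and Wo\'zniakowski \cite{KW92}.

\begin{lemma}\label{lem:lanczos}
Let $F(x)=\|\sum_ix_iA_i\|$ and $0<\eps\le1/6$. There is an algorithm with at most $Ck\eps^{-1/2}\ln(k/\eps)$ queries whose output $\widehat F(x)$ is always at most $F(x)$, and for every $x$ is at least $(1-\eps)F(x)$ with probability at least $1-\eps$.
\end{lemma}

\begin{proof}
Let $W$ be the symmetric dilation of $\sum_ix_iA_i$, as in Case 3 above. It has size $m\le2k$, and $\lmax(W)=\|W\|=F(x)$. Let $\chi$ be given by Lemma~\ref{lem:cheb} with $\Delta=\eps$, $R=2$ and $\eta=\eps^2/(4\sqrt m)$. The algorithm draws $\bg\sim N(0,I_m)$ and outputs the largest Rayleigh quotient of $W$ on the span of $\bg,W\bg,\dots,W^{\deg\chi}\bg$. This takes $m(\deg\chi+1)$ queries.

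We may assume $F(x)>0$. The matrix $Q=(1-\eps)I-W/F(x)$ has spectrum in $[-\eps,2]$, and it has a unit eigenvector $v$ with eigenvalue $-\eps$. The vector $z=\chi(Q)\bg$ lies in the span above, and
\[
z^\top Qz\le-\eps\langle\bg,v\rangle^2+2\eta^2|\bg|^2.
\]
With probability at least $1-\eps$, both $|\langle\bg,v\rangle|>\eps/2$ and $|\bg|^2\le2m/\eps$. Then $z^\top Qz<0$, so the Rayleigh quotient of $z$ exceeds $(1-\eps)F(x)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:regular}}

Let $p$ and $p'$ be the probabilities that $\widehat F\ge(1-\eps)t$ on the inputs $\bxi$ and $\bxi/(1+3\eps)$ respectively. Since $(1+3\eps)(1-\eps)>1+\eps$, Lemma~\ref{lem:lanczos} gives
\[
p\ge\Pr[\|\bX\|\ge t]-\eps,\qquad p'\le\Pr[\|\bX\|>(1+\eps)t].
\]
By Lemma~\ref{lem:kl}, the relative entropy of Bernoulli$(p)$ with respect to Bernoulli$(p')$ is at most $C\Gamma$.

Pinsker's inequality gives $p-p'\le C\sqrt\Gamma$. As $\eps\le C\sqrt\Gamma$, Item 1 follows. Under the hypothesis of Item 2 we have $p\ge1/3$. The relative entropy is at least $p\ln(1/p')-\ln2$, so $p'\ge\frac18e^{-C\Gamma}$. \qed

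\appendix

\section{The Two Baseline Bounds}\label{app:baseline}

\begin{proof}[Proof of Observation~\ref{obs:lower}]
Write $\|\bX\|=F(\bx)$, where $\bx\sim N(0,I_n)$ with $n\le k^2$ and $F$ is positively homogeneous. The variables $|\bx|$ and $\bx/|\bx|$ are independent, so $\E[F(\bx)\mid|\bx|]=|\bx|\cdot\E F(\bx)/\E|\bx|$. Conditioning does not increase variance, and hence
\[
\frac{\Var F(\bx)}{(\E F(\bx))^2}\ge\frac{\Var|\bx|}{(\E|\bx|)^2}\ge\frac cn.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Observation~\ref{obs:upper}]
Normalize the GOE so that its off-diagonal entries have variance $1$. Ledoux and Rider \cite{LR10} prove that $\Var\lmax(\bX)\le Ck^{-1/3}$. The norm is the larger of $\lmax(\bX)$ and $\lmax(-\bX)$, which have the same law, and the variance of a maximum is at most the sum of the variances. So $\Var\|\bX\|\le Ck^{-1/3}$. Finally, $\|\bX\|$ is at least the length of the first column, so $\E\|\bX\|\ge c\sqrt k$.
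\end{proof}

\end{document}
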